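# Small-time global exact controllability of a 3D Bose–Einstein condensate in a box with flexible walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Gross–Pitaevskii equation in a box whose hard walls can be displaced and bent. The shape of the box is the only control. In dimension three, and in every higher dimension, we prove that any smooth normalized state can be steered exactly to any other in any prescribed time. The interaction may have any sign and any size, so the initial state may be one that collapses when the walls are at rest. In dimension two we obtain approximate controllability in all Sobolev norms for every interaction, and exact controllability for weak interactions. The proof flattens the box in each direction in turn, and ends with a Nash–Moser iteration spread over consecutive time intervals.

**Key words:** Gross–Pitaevskii equation, moving domains, exact controllability, blow-up.

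## 1. Introduction

### 1.1 Background and original problem

Beauchard, Lange and Teismann [7] proved that the length of a one-dimensional box controls a condensate exactly near its ground state, for all but countably many chemical potentials. They left open the control of excited states and global exact controllability. Condensates in box traps are now produced in three dimensions [18], where a new obstacle appears: for attractive interactions, the wave function can blow up in finite time [21]. We solve the global problem in this setting.

In suitable units the equation is
$$
i\partial_\tau\Phi=-\Delta\Phi+\kappa|\Phi|^2\Phi\ \text{ in }\Omega(\tau)\subset\mathbb R^d,\qquad \Phi=0\ \text{ on }\partial\Omega(\tau),\tag{1}
$$
with $d\ge2$ and $\kappa\in\mathbb R$. Let $Q=(0,1)^d$, and let $\mathcal E$ be the Fréchet space of smooth functions on $\mathbb R^d$ that are odd and $2$-periodic in each variable.

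1. A *state* is a pair $(\mathbf L,\psi)$, with $\mathbf L\in(0,\infty)^d$, $\psi\in\mathcal E$ and $\|\psi\|_{L^2(Q)}=1$. It represents the wave function $(L_1\cdots L_d)^{-1/2}\psi(z_1/L_1,\dots,z_d/L_d)$ in the box $\prod(0,L_j)$.
2. The *control* is a *motion* $\Omega(\tau)=h(\tau,Q)$, where $h$ is smooth on $[0,T]\times\overline Q$ and each $h(\tau,\cdot)$ is an embedding.

Solutions are smooth up to the boundary, hence unique by an $L^2$ estimate. Every such solution in a box at rest takes its values in $\mathcal E$ (see the proof of Proposition 5).

### 1.2 Change of variables

We move one wall at a time. Write $x=(x_1,x')$. An *elementary motion* of the first wall is
$$h(\tau,x)=\big(L_1(1+\ell(\tau,x'))x_1,\ L_2x_2,\dots,L_dx_d\big).$$
Here $\ell>-1$ is smooth, even and $2$-periodic in each $x_j$. It vanishes near the initial time and is constant near the final time. The other walls are treated in the same way.

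Put $D=x_1\partial_1+\frac12$, $\Delta'=\sum_{j\ge2}L_j^{-2}\partial_j^2$ and $\kappa'=\kappa/(L_2\cdots L_d)$. With $t=\tau/L_1^2$ and $\psi=(\det\partial_xh)^{1/2}\,\Phi\circ h$, equation (1) becomes
$$
i\partial_t\psi=H_0\psi+L_1^2H_1\psi+\frac{\kappa'L_1}{1+\ell}|\psi|^2\psi,\tag{2}
$$
$$
H_0=-\frac{\partial_1^2}{(1+\ell)^2}+\frac{i\,\partial_t\ell}{1+\ell}D,\qquad H_1=-\sum_{j\ge2}L_j^{-2}\Big(\partial_j-\frac{\partial_j\ell}{1+\ell}D\Big)^2 .
$$
By odd reflection in $x'$, we solve (2) on $(0,1)\times\mathbb T^{d-1}$, where $\mathbb T=\mathbb R/2\mathbb Z$, with Dirichlet conditions. Both operators are symmetric.

If the wall stays flat, at position $L$, we use instead the variables of [10, 4, 7]: $dt=d\tau/L^2$ and $\psi=e^{i\dot Lx_1^2/4L}\xi$, the dot being $d/dt$. Then
$$
i\partial_t\xi=(-\partial_1^2+v\,x_1^2)\xi-L^2\Delta'\xi+\kappa'L|\xi|^2\xi,\qquad v=-\frac L4\,\frac{d^2}{dt^2}\frac1L .\tag{3}
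$$

### 1.3 Main results

**Theorem 1.** *Let $d\ge3$, $\kappa\in\mathbb R$ and $T>0$. For any two states there is a motion on $[0,T]$, at rest near both ends, such that the solution of (1) issued from the first state is smooth on $[0,T]$ and equals the second state at time $T$. The same holds for $d=2$ if $|\kappa|\le\nu_0$, where $\nu_0>0$ is an absolute constant.*

**Theorem 2.** *Let $d\ge2$ and $\kappa\in\mathbb R$. For any states $(\mathbf L,\psi)$, $(\mathbf L',\psi')$, any $s\in\mathbb N$ and any $\eta>0$, a finite succession of elementary motions, of total duration less than $\eta$, steers $(\mathbf L,\psi)$ to a state $(\mathbf L',\psi_f)$ with $\|\psi_f-\psi'\|_{H^s}<\eta$.*

**Remark 3.** Theorem 1 covers ground states, excited states, states with vortices, and smooth states that blow up in the box at rest. No parameter is required to be generic. On the other hand, our motions are fast and pass through very thin boxes, and we do not estimate their size.

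### 1.4 Structure of this article

Section 2 gives an energy estimate. Sections 3 and 4 prove local exact controllability, in any time, near the ground state of a cube of side $\Lambda$ when $\kappa\Lambda^{2-d}$ is small.

The global argument acts on the *chords* $(0,1)\times\{x'\}$. In a very thin box they decouple and obey linear equations, which a bent wall controls simultaneously (Section 5). Section 6 shows that the box can be flattened, and restored, so quickly that the interaction has almost no effect. The remaining effect is small only in a norm without $x_1$-derivatives. In Section 7 we remove it by matching the mass carried by each chord, and we prove the theorems. Section 8 lists open questions.

### 1.5 A brief review of earlier work

For the linear equation in a moving interval, exact controllability near eigenstates is due to Beauchard [5], and global approximate controllability to Balmaseda, Lonigro and Pérez-Pardo [3]. Moyano [24] proved a local exact result for radial data in a disc. Duca, Joly and Turaev [16] proved approximate controllability in $L^2$ of the linear equation, in any dimension $d\ge2$, by slow deformations. For the nonlinear equation controlled by its domain, the only earlier result we know is the local, one-dimensional theorem of [7].

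When the control is a potential, local exact results for the nonlinear equation in one dimension are in [8, 17], and small-time approximate results in [9] (linear) and [6] (logarithmic). Recently Nersesyan obtained approximate controllability in Sobolev spaces for periodic nonlinear equations [26], and small-time global exact controllability on the circle with five potentials [27]. Those controls act in the interior of the domain.

We borrow several tools. Iteration over shrinking time intervals is surveyed in [23] and used for bilinear parabolic problems in [1]. Nash–Moser schemes for the control of Schrödinger equations appear in [5, 2]. Section 3 uses arguments of Burq–Zworski [12] and Haraux [19]. Section 5 combines resonant averaging [13] with the bracket technique of ensemble control [22]. Strichartz estimates with values in a transverse Sobolev space are used in [28].

### 1.6 Notation

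We write $\|\cdot\|$ for $L^2$ and $\ell^2$ norms, $e_p(x_1)=\sqrt2\sin(p\pi x_1)$, and $\mathfrak s(x')=\prod_{j\ge2}\sin(\pi x_j)$. Let $\mathcal A$ be the algebra of smooth functions on $\mathbb T^{d-1}$ that are even in each variable. Division by $\mathfrak s$ sends smooth functions that are odd in each variable to $\mathcal A$, and costs $d-1$ derivatives.

The norm of $\mathcal H^k=L^2((0,1),H^k(\mathbb T^{d-1}))$ is denoted by $|\cdot|_k$. For $\psi\in\mathcal E$ we set
$$
w(\psi)(x')=\big\|(\psi/\mathfrak s)(\cdot,x')\big\|_{L^2(0,1)} .\tag{4}
$$
The map $w$ is continuous from $\mathcal H^{2d}$ to $C^0$. From $\mathcal H^{r+2d}$ to $C^r$, it is bounded together with its first two differentials on bounded sets where $w$ is bounded away from zero.

For $N\ge1$ we use the weighted norms
$$
\|u\|_{s,N}=\|u\|+N^{-s}\|u\|_{H^s},\qquad [b]_{s,N}(t)=\max_{2j+|\alpha|\le s}N^{-2j-|\alpha|}\|\partial_t^j\partial_x^\alpha b(t)\|_\infty .
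$$
For a differential operator or a polynomial, $[\cdot]_{s,N}$ is applied to the coefficients.

## 2. Well posedness

On $\Sigma=(0,1)\times\prod_{j\ge2}\mathbb R/P_j\mathbb Z$, where $d=1$ is allowed, consider
$$
i\partial_tu=(-\Delta+B(t))u+G(t,x,u)+F,\qquad u|_{\partial\Sigma}=0 .\tag{5}
$$
Here $B$ is a symmetric differential operator of order at most two, $-\Delta+B$ is elliptic, and $G$ is a polynomial of degree at most three in $(u,\bar u)$ without constant term. All coefficients are smooth.

**Proposition 4.** *Let $s\ge2$ be even, $N\ge1$, $\gamma=N^2[B]_{s,N}+[G]_{s,N}$ and $\mathcal F=[F]_{s,N}$. Let $u$ be a smooth solution of (5). Assume that $\gamma$, $\mathcal F$, $\|u\|_\infty$ and the inverse of the ellipticity constant are at most $M$. Then*
$$
\|u(t)\|_{s,N}\le Ce^{C\int_0^t\gamma}\Big(\|u(0)\|_{s,N}+\sup_{[0,t]}\mathcal F+\int_0^t\mathcal F\Big).
$$
*The constant $C$ depends only on $s$, $M$, a lower bound for the periods and, if $F\neq0$, an upper bound for them. If $G=0$, the bounds on $\mathcal F$ and $u$ are not needed.*

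**Proof of Proposition 4:** Put $D_t=N^{-2}\partial_t$, and use the equation to eliminate time derivatives. Then $D_t^j(N^{-1}\partial_x)^\alpha u$ is a sum of products of bounded coefficients and scaled space derivatives of $u,\bar u$, of total order at most $2j+|\alpha|$. Every term that does not contain $u$ contains $F$. Moser's inequality
$$\Big\|\prod_{l=1}^n\partial^{\alpha_l}u\Big\|\le C\|u\|_\infty^{n-1}\|u\|_{H^{|\alpha_1|+\dots+|\alpha_n|}}$$
therefore gives, for $2j+m\le s$,
$$
\|D_t^ju\|_{m,N}\le C(\|u\|_{2j+m,N}+\mathcal F),\qquad \|D_t^jG\|_{m,N}\le C\gamma(\|u\|_{2j+m,N}+\mathcal F).\tag{6}
$$

If $U$ vanishes on $\partial\Sigma$, then $\|U\|_{m+2,N}\le C(N^{-2}\|(-\Delta+B)U\|_{m,N}+\|U\|)$. This is uniform in $N$ and in large periods: dilate by $N$ and sum local elliptic estimates. Apply it to $U=D_t^ju$, with $2j+m+2=s$. By the equation and (6),
$$\|D_t^ju\|_{m+2,N}\le C\big(\|D_t^{j+1}u\|_{m,N}+\|u\|_{s-2,N}+\mathcal F\big).$$
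Chaining these inequalities and interpolating, we get $\|u\|_{s,N}\le C(Z+\mathcal F)$, where $Z=\|D_t^{s/2}u\|+\|u\|$.

Since $D_t^{s/2}u$ vanishes on $\partial\Sigma$ and $-\Delta+B$ is symmetric,
$$\dot Z\le\|[D_t^{s/2},B]u\|+\|D_t^{s/2}G\|+\|G\|+C\mathcal F\le C\gamma Z+C\mathcal F .$$
Gronwall's lemma, and (6) at $t=0$, conclude the proof. $\Box$

**Proposition 5.** *Fix an elementary motion and $\psi\in\mathcal E$. Equation (2) has a unique maximal smooth solution issued from $\psi$, which continues as long as it is bounded. Suppose that it reaches the end of the motion. Then its final value belongs to $\mathcal E$. If moreover $\psi_n\to\psi$ in $\mathcal E$, the solutions issued from $\psi_n$ reach the end for large $n$, and their final values converge in $\mathcal E$ to that of $\psi$.*

**Proof of Proposition 5:** The wall starts at rest and $\psi\in\mathcal E$, so all compatibility conditions hold. Local existence of smooth solutions is then classical; see [15] for the linear flow and [20] for regularity and nonlinear terms. Oddness in $x'$ follows from uniqueness, and the continuation criterion from Proposition 4.

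Suppose that a flat wall is at rest, and that the derivatives $\partial_1^{2j}\psi$, $j\le n$, vanish on it. Every term of $\partial_1^{2n}(|\psi|^2\psi)$ has a factor of even order. So the equation shows that $\partial_1^{2n+2}\psi$ vanishes there too. By induction, the odd extension is smooth.

Finally, as long as the solution issued from $\psi_n$ stays within distance $1$ in $L^\infty$ of the one issued from $\psi$, it is bounded in every $H^s$ and converges in $L^2$. Interpolation and a continuity argument give the last assertion. $\Box$

## 3. Spectral analysis and consequences

In Sections 3 and 4 the box is a cube of side $\Lambda$. At rest, (2) reads $i\partial_t\psi=-\Delta\psi+\nu|\psi|^2\psi$ with $\nu=\kappa\Lambda^{2-d}$. We assume $|\nu|\le\nu_0$, where $\nu_0$ is small and depends only on $d$. All constants are uniform in $\nu$.

### 3.1 Normal modes

The implicit function theorem gives a real $\phi\in\mathcal E$ close to $\prod e_1(x_j)$, and $\mu$ close to $d\pi^2$, such that
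$$-\Delta\phi+\nu\phi^3=\mu\phi,\qquad\|\phi\|=1,\qquad \phi\Big/\prod_j\sin(\pi x_j)>0\ \text{ on }\overline Q .$$
Let $\mathcal L_-=-\Delta-\mu+\nu\phi^2$ and $\mathcal L_+=\mathcal L_-+2\nu\phi^2$. Then $\mathcal L_-\phi=0$ and $\mathcal L_+\phi=2\nu\phi^3$.

Let $P$ be the orthogonal projection onto $X=\phi^\perp\subset L^2(Q,\mathbb R)$. The first Dirichlet eigenvalue is simple, so the forms of $-\Delta-\mu$ and of $\mathcal L_\pm$ are coercive on $X\cap H^1_0$. On this space we diagonalize $\langle\mathcal L_+f,f\rangle$ together with the compact form $\langle\mathcal L_-^{-1}f,f\rangle$. This gives $f_j,g_j\in X\cap\mathcal E$ and $\omega_j>0$, for $j\ge1$, with
$$
P\mathcal L_+f_j=\omega_jg_j,\qquad\mathcal L_-g_j=\omega_jf_j,\qquad\langle f_j,g_l\rangle=\delta_{jl}.\tag{7}
$$
The min-max principle gives $\omega_j\ge j^{2/d}/C$. The families $(\omega_j^{-1/2}f_j)$ and $(\omega_j^{1/2}f_j)$ are orthonormal bases for the two forms. By interpolation, $(f_j)$ is a Riesz basis of $X$, and so is the dual family $(g_j)$.

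We extend the indices to $\mathbb Z$ by $\omega_{-j}=-\omega_j$, $f_{-j}=f_j$, $g_{-j}=-g_j$ for $j\geq1$, and
$$\omega_0=0,\qquad f_0=g_0=\phi-(P\mathcal L_+P)^{-1}P\mathcal L_+\phi=\phi+O(\nu).$$
Thus $P\mathcal L_+f_0=0$. For a finite complex sequence $c$, put $f[c]=\sum c_jf_j$, $g[c]=\sum c_jg_j$ and $\mathcal Wc=(\omega_jc_j)$. Then
$$
\|f[c]\|^2+\|g[c]\|^2\asymp\|c\|^2,\qquad\|\nabla f[c]\|^2+\|\nabla g[c]\|^2\asymp\sum(1+|\omega_j|)|c_j|^2,\tag{8}
$$
$$
\begin{aligned}
f[\mathcal Wc]&=(-\Delta-\mu)g[c]+\nu\phi^2g[c]-c_0\mathcal L_-f_0,\\
g[\mathcal Wc]&=(-\Delta-\mu)f[c]+3\nu\phi^2f[c]-2\nu\langle f[c],\phi^3\rangle\phi .
\end{aligned}\tag{9}
$$
By (9) and elliptic regularity,
$$
\|f[c]\|_{H^s}\le C_sN^s\|c\|\quad\text{if $c$ is supported in }\{|\omega_j|\le N^2\}.\tag{10}
$$

### 3.2 Observability in short time

Let $O_kc$ be the trace of $\partial_kf[c]$ on the face $\{x_k=1\}$, and let $c(t)=e^{-it\mathcal W}c$.

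**Proposition 6.** *Let $N$ be large, let $T_N=(\log N)^{-1/(d+1)}$, and let $I_1,\dots,I_d\subset[0,1]$ be intervals of length $T_N$. If $c$ is supported in $\{|\omega_j|\le N^2\}$, then*
$$\|c\|^2\le N^5\sum_{k=1}^d\int_{I_k}\|O_kc(t)\|^2dt .$$

**Proof of Proposition 6:** Write $T=T_N$ and $E_k(c)=\|\partial_kf[c]\|^2+\|\partial_kg[c]\|^2$. Poincaré's inequality and (8) give $\|c\|^2\le CE_k(c)$.

*First step: for every $\omega\in\mathbb R$,*
$$
E_k(c)\le C\big(\|O_kc\|^2+\|(\mathcal W-\omega)c\|^2\big).\tag{11}
$$
Let $\omega\ge0$, $p=f[c]+g[c]$, $q=f[c]-g[c]$ and $\sigma=\|(\mathcal W-\omega)c\|+|\nu|\|c\|$. By (9),
$$\|(-\Delta-\mu-\omega)p\|+\|(-\Delta-\mu+\omega)q\|\le C\sigma .$$
Since $q\perp\phi$, coercivity gives $(1+\omega)\|q\|\le C\sigma$, and then $\|q\|_{H^2}\le C\sigma$. Rellich's identity
$$\operatorname{Re}\langle(-\Delta-\mu-\omega)p,\ 2x_k\partial_kp+p\rangle=2\|\partial_kp\|^2-\int_{x_k=1}|\partial_kp|^2$$
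and the relation $p=2f[c]-q$ give $\|\partial_kp\|^2\le C(\|O_kc\|^2+\sigma^2)$. The term $\nu^2\|c\|^2$ is absorbed for small $\nu_0$.

For $\omega\le0$, exchange $c_j$ and $c_{-j}$. This preserves $f[c]$ and changes $g[c]$ into $2c_0f_0-g[c]$, so it changes $E_k$ by a bounded factor.

*Second step: high frequencies.* Apply (11) to the Fourier transform in time of $\eta(t)c(t)$, where $\eta$ is a test function. Plancherel's theorem gives
$$\int\eta^2E_k(c(t))\,dt\le C\int\eta^2\|O_kc(t)\|^2dt+C\|\dot\eta\|^2\|c\|^2 .$$
With a widely spread $\eta$, we obtain a constant $T_0\ge1$ such that
$$
\|c\|^2\le C\int_0^{T_0}\|O_1c(t)\|^2dt .\tag{12}
$$

By (9), $|\frac d{dt}E_k(c(t))|\le CE_k(c(t))$, because the two terms containing $\Delta$ cancel. Take $\eta$ supported in the first half $I_k'$ of $I_k$, sum over $k$ and use (8):
$$T\sum|\omega_j||c_j|^2\le C\sum_k\int_{I_k'}\|O_kc(t)\|^2dt+CT^{-1}\|c\|^2 .$$
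Hence there is $C_1$ such that
$$
\|c\|^2\le C\sum_k\int_{I'_k}\|O_kc(t)\|^2dt\quad\text{if $c$ is supported in }\{|\omega_j|\ge C_1T^{-2}\}.\tag{13}
$$

*Third step: conclusion.* Put $\mathcal O^2=\sum_k\int_{I_k}\|O_kc(t)\|^2dt$. At most $n=\lceil CT^{-d}\rceil$ indices satisfy $|\omega_j|\le C_1T^{-2}+1$. So $[C_1T^{-2},C_1T^{-2}+1]$ contains an open interval of length $1/(n+1)$ free of the numbers $|\omega_j|$. Split $c=c^\flat+c^\sharp$ below and above this gap.

For each low index $l$, apply to $Y(t)=O_kc(t)$ the operator
$$Y\mapsto Y(t)-\int_0^1e^{i\omega_l\delta\theta}\,Y(t+\delta\theta)\,d\theta,\qquad\delta=\frac T{2n}.$$
It multiplies $c_j$ by $m(\delta(\omega_j-\omega_l))$, where $m(x)=1-\int_0^1e^{-ix\theta}d\theta$. We have $m(0)=0$ and $|m(x)|\ge\min(1,|x|)/C$. The product of these operators removes $c^\flat$, and has norm at most $2^n$ from $L^2(I_k)$ to $L^2(I_k')$. By (13), $\|c^\sharp\|\le(Cn^2/T)^n\mathcal O$. By (10),
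$$\|O_1c^\flat(\cdot)\|_{L^2(I_1)}\le\mathcal O+CN^2\|c^\sharp\| .$$

We now use the Turán–Nazarov inequality [25]. If $y$ is a sum of $n$ exponentials with real frequencies, and $E$ is a measurable subset of an interval $I$, then $\sup_I|y|\le(C|I|/|E|)^{n-1}\sup_E|y|$. By taking scalar products, this extends to Hilbert-valued $y$. Take $y=O_1c^\flat(t)$ and $I=[0,T_0]$. Let $E$ be the set of points of $I_1$ where $\|y\|^2$ is at most twice its mean over $I_1$, so that $|E|\ge T/2$. With (12), we obtain
$$\|c\|^2\le N^4\exp\big(CT^{-d}\log(1/T)\big)\,\mathcal O^2 .$$
The exponential is at most $N$ for large $N$. $\Box$

## 4. Local exact controllability

**Proposition 7.** *There is an integer $s_0$ with the following property. For every $T>0$ there is $\delta>0$ such that, if $\psi_0\in\mathcal E$, $\|\psi_0\|=1$ and $\|\psi_0-\phi\|_{H^{s_0}}<\delta$, then for some motion the box is again the cube at rest, and $\psi(t)=e^{-i\mu t}\phi$, for all $t\ge T$.*

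Bending a wall changes the principal part of (2), so the linearization loses derivatives. We correct only the frequencies below $N$, and then start again on a new time interval with a larger $N$. Only the linearization at $\phi$ is needed. We write $\psi=e^{-i\mu t}(\phi+u)$ and set $a=5d+16$.

**Proposition 8.** *Let $N$ be large, and let $u_0\in\mathcal E$ satisfy $\|\phi+u_0\|=1$ and $\|u_0\|_{2d,N}\le N^{-a}$. There are successive elementary motions $\ell_1,\dots,\ell_d$ of the $d$ walls, each returning to the cube, of total duration $3dT_N$, such that for every even $s\ge2d$*
$$
\sup_t\big(\|u\|_{s,N}+\max_k[\ell_k]_{s,N}\big)\le C_sN^a\|u_0\|_{s,N},\tag{14}
$$
$$
\|u(3dT_N)\|\le C_sN^a\big(\|u_0\|_{s,N}^2+N^{-s}\|u_0\|_{H^s}\big).\tag{15}
$$

**Proof of Proposition 8:** *First step: coordinates.* Put
$$z_j[u]=\langle\operatorname{Re}u,g_j\rangle+i\langle\operatorname{Im}u,f_j\rangle\quad(j\ne0),\qquad z_0[u]=i\langle\operatorname{Im}u,f_0\rangle .$$
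Then $z_{-j}=-\overline{z_j}$, and $\|u\|\asymp\|z[u]\|+|\operatorname{Re}\langle u,\phi\rangle|$. Conservation of mass gives $\operatorname{Re}\langle u,\phi\rangle=-\|u\|^2/2$ along the solution.

For $u\in\mathcal E$ and $j\neq0$, (7) gives $-i\omega_jz_j[u]=z_j[\mathcal L_-\operatorname{Im}u-i\mathcal L_+P\operatorname{Re}u]$. Iterating, we get
$$
\|\mathcal W^{s/2}z[u]\|\le C_s\|u\|_{H^s}.\tag{16}
$$

*Second step: the control.* Wall $k$ moves during $J_k=(3(k-1)T_N,3kT_N)$. Let $I_k$ be the middle third of $J_k$. We look for functions $\beta_k^0$ on $I_k\times\{x_k=1\}$ such that
$$\sum_k\int_{I_k}e^{i\omega_jt}\langle\beta^0_k,\partial_kf_j\rangle\,dt=-iz_j[u_0]\qquad\text{whenever }|\omega_j|\le N^2 .$$
Proposition 6 bounds the inverse of the Gram matrix. It gives a solution $\mathbf 1_{I_k}O_kc(t)$, with $c$ supported on these modes and $\|c\|\le CN^5\|u_0\|$. Since $z_{-j}=-\overline{z_j}$, its real part is also a solution. We take this real part as $\beta_k^0$.

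Let $\chi$ be a real even Schwartz function whose Fourier transform $\hat\chi$ equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. Let $\beta^1_k$ be the convolution in time of $\beta_k^0$ with $N^2\chi(N^2t)$. Let $\beta_k=\theta_k\beta_k^1$, where $\theta_k\in C_c^\infty(J_k)$ is a cutoff at scale $T_N$, equal to $1$ within distance $T_N/2$ of $I_k$.

Since $N^2T_N\ge N$, each time derivative of $\beta_k^1-\beta_k$ is $O(N^{-\infty}\|u_0\|)$ in $L^1(\mathbb R,L^2)$. Also $\|\partial_kf_j\|_{L^2(x_k=1)}\le C(1+|\omega_j|)$. Integrating by parts in time, we obtain, in $\ell^2(\mathbb Z)$,
$$
\sum_k\int e^{i\omega_jt}\langle\beta_k,\partial_kf_j\rangle\,dt=-i\hat\chi(\omega_j/N^2)\,z_j[u_0]+O(N^{-\infty}\|u_0\|).\tag{17}
$$

We set $\ell_k=-\beta_k/\partial_k\phi|_{x_k=1}$. This function is real, smooth, even and periodic in the tangential variables. By (10) and Sobolev embedding,
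$$
[\ell_k]_{s,N}\le C_sN^{2d+5}\|u_0\| .\tag{18}
$$

*Third step: proof of (14).* On $J_k$, the function $u$ solves an equation (5) with
$$F=B\phi+\nu\big((1+\ell_k)^{-1}-1\big)\phi^3,\qquad[G]_{s,N}\le C_s,\qquad[B]_{s,N}+[F]_{s,N}\le C_sN^{2d+7}\|u_0\| .$$
As long as $\|u\|_\infty\le1$, Proposition 4, applied on each $J_k$ in turn, gives
$$
\|u\|_{s,N}\le C_sN^{2d+7}\|u_0\|_{s,N}.\tag{19}
$$
We have $\|u\|_\infty\le CN^{d/2}\|u\|_{2d,N}$. So the case $s=2d$ gives $\|u\|_\infty\le\frac12$ for large $N$. The solution therefore exists throughout, and (14) holds.

*Fourth step: proof of (15).* Consider $J_1$; the other intervals are alike. Write $\ell=\ell_1$ and $q=\ell D\phi$. The part of $B$ that is linear in $\ell$ is $[\ell D,-\Delta]+i(\partial_t\ell)D$. Using the equation of $\phi$, we find that the part of $F$ that is linear in $\ell$ is $i\partial_tq-\mathcal L_+q$. Hence $\tilde u=u-q$ satisfies
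$$i\partial_t\tilde u=\mathcal L_+\operatorname{Re}\tilde u+i\mathcal L_-\operatorname{Im}\tilde u+R .$$
It equals $\beta_1$ on $\{x_1=1\}$ and vanishes on the other faces.

The remainder $R$ consists of $Bu$ and of terms without derivatives of $u$ that are at least quadratic in $(\ell,u)$. By (18) and (19), $\|R\|\le CN^a\|u_0\|^2_{2d,N}$. Moreover $\langle q,\phi\rangle=0$, so $\operatorname{Re}\langle\tilde u,\phi\rangle=-\|u\|^2/2$. Green's formula and (7) then show that $z=z[\tilde u]$ satisfies, in $\ell^2$,
$$\dot z_j=-i\omega_jz_j-i\sum_k\langle\beta_k,\partial_kf_j\rangle+O\big(N^a\|u_0\|_{2d,N}^2\big).$$
At the ends of each $J_k$ we have $\tilde u=u$. By (17), up to errors allowed in (15), the final value of $z_j$ has modulus $|1-\hat\chi(\omega_j/N^2)|\,|z_j[u_0]|$. By (16), this sequence has norm at most $C_sN^{-s}\|u_0\|_{H^s}$. $\Box$

**Proof of Proposition 7:** We apply Proposition 8 repeatedly, with $N_{n+1}=N_n^{3/2}$. The total duration is $3d\sum T_{N_n}\le C(\log N_0)^{-1/(d+1)}$, which is less than $T$ for large $N_0$.

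Let $u_n$ be the value of $u$ at the start of step $n$. Put $\alpha_n=\|u_n\|$ and $\sigma_n=N_n^{-s}\|u_n\|_{H^s}$. Then (14) and (15) give
$$
\sigma_{n+1}\le C_sN_n^{a-s/2}(\alpha_n+\sigma_n),\qquad\alpha_{n+1}\le C_sN_n^a\big((\alpha_n+\sigma_n)^2+\sigma_n\big).\tag{20}
$$
Take $s=s_0=16a$ and $N_0$ large. The bounds $\alpha_n\le N_n^{-3a}$ and $\sigma_n\le N_n^{-6a}$ hold at $n=0$ if $\delta$ is small. They imply the hypothesis of Proposition 8, and they propagate by (20). So all the steps can be performed.

Now let $s\ge s_0$ be any even integer. The first inequality in (20) shows that $\sigma_n$ is bounded, and then that $\sigma_n=O(N_n^{-(s-2a)/3})$. Suppose $\alpha_n=O(N_n^{-b})$. The second inequality, with $s$ large, gives $\alpha_n=O(N_n^{-(4b-2a)/3})$. Starting from $b=3a$, the exponent tends to infinity.

Thus $\alpha_n=O(N_n^{-\infty})$, and by interpolation $\|u_n\|_{H^s}=O(N_n^{-\infty})$ for every $s$. By (14) and the equation, the wall displacements and $u$ tend to zero with all their derivatives at the end of the process. Their extensions by zero are smooth. $\Box$

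## 5. The thin box

In this section $\ell$ is compactly supported in time. Setting $L_1=0$ in (2) gives the *limit system* $i\partial_t\psi=H_0\psi$. It is a family of linear equations on $(0,1)$, with parameter $x'$.

Its solutions, with or without a smooth source, are estimated by Proposition 4 in dimension one. One applies it to $\partial_{x'}^\beta\psi$, by induction on $|\beta|$, with the commutator as a source. In particular, the map $U_\ell$ from initial to final values is continuous on $\mathcal E$.

**Proposition 9.** *Fix $\ell$ and $L_2,\dots,L_d$. Let $L_1=\varepsilon_n\to0$, and let $\psi_n\to\psi$ in $\mathcal E$. For large $n$, the solution of (2) issued from $\psi_n$ reaches the end of the motion. Its final value tends to $U_\ell\psi$ in $\mathcal E$. The physical duration is $O(\varepsilon_n^2)$.*

**Proof of Proposition 9:** Write $\varepsilon=\varepsilon_n$, and call the solution $\Psi$. Insert $\Psi^J=\sum_{j<J}\varepsilon^j\Psi_j$ into (2), with $\Psi_0(0)=\psi_n$ and $\Psi_j(0)=0$ for $j\ge1$. Each $\Psi_j$ solves the limit system with a source built from the previous ones. The compatibility conditions hold, because near $t=0$ everything belongs to $\mathcal E$. So the $\Psi_j$ are bounded in $C^\infty$ uniformly in $n$, and $\Psi^J$ solves (2) up to $O(\varepsilon^J)$.

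As long as $\|\Psi-\Psi_0\|_\infty\le1$, the $L^2$ estimate gives $\|\Psi-\Psi^J\|\le C\varepsilon^J$. In the variables $(x_1,L_jx_j/\varepsilon)$, equation (2) has the form (5), with $F=0$ and uniform bounds on the coefficients. Proposition 4 therefore gives $\|\Psi\|_{H^{2s}}\le C\varepsilon^{-2s}$ in the original variables. By interpolation, $\|\Psi-\Psi^J\|_{H^s}\le C\varepsilon^{J/2-s}$. Taking $J>2s$ and $s>d/2$ closes the continuity argument and gives the convergence. $\Box$

Let $\mathcal R(\psi)$ be the closure in $\mathcal E$ of the set of all $U_\ell\psi$. Let $E_{pq}$ be the operator on $L^2(0,1)$ that maps $e_q$ to $e_p$ and the other basis vectors to $0$. Let $\mathfrak k$ be the real span of the operators
$$K_{pq}(b)=b(x')E_{pq}-\overline{b(x')}E_{qp},\qquad b\in\mathcal A,\quad p\neq q .$$

**Proposition 10.** *Let $\psi\in\mathcal E$.*

*(i) If $K\in\mathfrak k$ and $S_1,S_2$ are unitary operators on $L^2(0,1)$, then $S_2e^KS_1\psi$ lies in the closure of $\mathcal R(\psi)$ in every $\mathcal H^k$.*

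*(ii) If $\psi'\in\mathcal E$ and $w(\psi)=w(\psi')>0$, then $\psi'\in\mathcal R(\psi)$.*

**Proof of Proposition 10:** Let $\mathcal G$ be the set of continuous operators $U$ on $\mathcal E$ such that $U\psi\in\mathcal R(\psi)$ for all $\psi$. It is stable under composition and pointwise limits.

Let $\mathfrak g$ be the set of skew-Hermitian matrices $K$ of finite size, with entries in $\mathcal A$, such that $e^{\sigma K}\in\mathcal G$ for all real $\sigma$. The product formulas for sums and commutators of matrices converge in $C^\infty(\mathbb T^{d-1})$. So $\mathfrak g$ is a Lie algebra.

*First step: averaging.* Integration by parts gives
$$D_{pq}:=\langle De_q,e_p\rangle=\frac{2(-1)^{p+q}pq}{q^2-p^2}\quad(p\ne q),\qquad D_{pp}=0 .$$
We claim that, for $m\ge1$ and $b\in\mathcal A$, the finite sum
$$K=\sum_{q^2-p^2=m}D_{pq}K_{pq}(b)$$
belongs to $\mathfrak g$.

Fix a real $\zeta\in C_c^\infty(0,1)$ with integral $1$. For large $n\in\frac2\pi\mathbb N$, use on $[0,n]$ the control
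$$\ell=\frac{2}{\pi^2mn}\,\zeta(t/n)\operatorname{Im}\big(b(x')e^{i\pi^2mt}\big).$$
The coefficients of $H_0+\partial_1^2$ are $O(1/n)$, with all their derivatives. By Proposition 4, the solution is bounded in $C^\infty$ on $[0,n]$, uniformly in $n$.

Fix $x'$, write the solution as $\sum c_pe^{-i\pi^2p^2t}e_p$, and set $\sigma=t/n$. The sequences $c(\sigma)$ are uniformly Lipschitz in $\sigma$ and stay in a compact subset of $\ell^2$. They satisfy
$$\frac{dc_p}{d\sigma}=2i\pi^2p^2n\ell\,c_p+\zeta(\sigma)\big(be^{i\pi^2mt}+\bar be^{-i\pi^2mt}\big)\sum_qe^{i\pi^2(p^2-q^2)t}D_{pq}c_q+O(1/n).$$
By the Ascoli and Riemann–Lebesgue theorems, $c$ converges to the solution of $dc/d\sigma=\zeta(\sigma)Kc$. At $t=n$ all the phases $e^{-i\pi^2p^2t}$ equal $1$. With the uniform bounds, this gives $U_\ell\psi\to e^K\psi$ in $\mathcal E$. Since $b$ is arbitrary, the claim follows.

*Second step: $\mathfrak k\subset\mathfrak g$.* Suppose that $K_{pq}(b)\in\mathfrak g$ for all $b$ and all $p<q\le r$. Apart from $(r,r+1)$, the solutions of $q^2-p^2=2r+1$ have $q-p\ge3$, hence $q\le r$. So the first step gives $K_{r,r+1}(b)\in\mathfrak g$. For $p<r$ we then use $[K_{pr}(1),K_{r,r+1}(b)]=K_{p,r+1}(b)$. This completes the induction on $r$.

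*Third step: proof of (i).* The constant elements of $\mathfrak k$ generate $\mathfrak{su}(r)$ for every $r$. So $\mathcal G$ contains $SU(r)$, extended by the identity. Every unitary operator on $L^2(0,1)$ is a strong limit of such matrices, and the convergence is also strong on $\mathcal H^k$. This proves (i).

*Fourth step: proof of (ii).* Let $\Pi_r$ be the projection on $e_1,\dots,e_r$. For large $r$, the function $\eta=\Pi_r\psi/(\mathfrak s\,w(\Pi_r\psi))$ is a smooth even field of unit vectors in $\mathbb C^r$. The matrix $K=e_{r+1}\eta^*-\eta\,e_{r+1}^*$ belongs to $\mathfrak k$, and $U=e^{\pi K/2}=1+K+K^2$ maps $\eta$ to $e_{r+1}$. Define $U'$ from $\psi'$ in the same way. Then
$$U'^{-1}U\,\Pi_r\psi=\frac{w(\Pi_r\psi)}{w(\Pi_r\psi')}\,\Pi_r\psi'\longrightarrow\psi'\quad\text{in }\mathcal E .$$
The norms of $U$ and $U'^{-1}$ on $H^s$ grow polynomially in $r$, while $(1-\Pi_r)\psi=O(r^{-\infty})$ in $\mathcal E$. Hence $U'^{-1}U\psi\to\psi'$. $\Box$

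## 6. Fast compression

**Proposition 11.** *Fix a box $\mathbf L$, $k\ge d$ and $R>0$. For large $V$, and then for all small $\varepsilon$, there is a flat motion of the first wall from $L_1$ to $\varepsilon$, of duration $\tau_*\le C/V$, and a unitary operator $S$ on $L^2(0,1)$, both depending only on $L_1,V,\varepsilon$, with the following properties.*

*Let $\psi\in\mathcal E$ and $|\psi|_k\le R$. The solution with initial value $\psi$, and the solution with final value $\psi$, exist during the whole motion. Call their values at the other end $\mathcal C\psi$ and $\mathcal C^{-1}\psi$.*

*(i) On this ball, the maps $\mathcal C^{\pm1}-(e^{i\tau_*\Delta'}S)^{\pm1}$ are Lipschitz for $|\cdot|_k$, with constant $CV^{-1/4}$.*

*(ii) For every $s$ there is $p$, depending only on $s$ and $d$, such that*
$$\|\mathcal C^{\pm1}\psi\|_{H^s}+\|S^{\pm1}\psi\|_{H^s}\le C_sV^p(1+\|\psi\|_{H^p})^p .$$

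*The constants do not depend on $V$ or $\varepsilon$.*

**Proof of Proposition 11:** *First step: the motion.* We work with (3) on $[0,2n]$, where $n\ge2$ is real. Put $\delta=V^{-9}$ and
$$\frac1{L(t)}=\frac1{L_1}+V\int_0^t\vartheta(t/\delta)\,\varrho(t)\,\chi(t/n)\,dt .$$
The fixed smooth functions are chosen as follows:

- $\vartheta$ increases from $0$ on $[0,\frac12]$ to $1$ on $[1,\infty)$;
- $\varrho\ge1$ equals $1$ on $[0,1]$ and $t$ on $[2,\infty)$;
- $\chi$ decreases from $1$ on $[0,1]$ to $0$ on $[\frac32,\infty)$.

We choose $n$ so that $L(2n)=\varepsilon$. The wall is at rest near both ends, so $\xi=\psi$ there.

We have $\int_0^\delta|v|\le CV$. On $[\delta,1]$, $v=0$ and $L\le C/(1+Vt)$. On $[1,2n]$,
$$|\partial_t^jv|\le C_jt^{-2},\qquad|\partial_t^jL|\le C_jV^{-1}t^{-2}.$$
Thus $\tau_*=\int L^2dt\le C/V$. The linear propagator $\mathcal U$ of (3) is the product of a unitary propagator in $x_1$ and of the group generated by $i\Delta'$. Over the whole motion it equals $e^{i\tau_*\Delta'}S$, which defines $S$.

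*Second step: a trilinear estimate.* Bourgain's embedding $X^{0,3/8}\subset L^4$ [11] gives, for $|I|\le1$,
$$\|e^{it\partial_1^2}f\|_{L^4(I\times\mathbb T)}\le C|I|^{1/8}\|f\| .$$
By Minkowski's inequality, this extends to functions with values in $H^k(\mathbb T^{d-1})$, a space on which $e^{i\tau\Delta'}$ is unitary. Treating $vx_1^2$ by Duhamel's formula, we get
$$\|\mathcal U(\cdot,t')f\|_{L^4(I\times(0,1),H^k)}\le\lambda_I|f|_k,\qquad\lambda_I=C|I|^{1/8}\Big(1+\int_I|v|\Big).$$

Cut $[0,2n]$ at $\delta$, at $V^{-1/2}$ and at the integers. With $I$ running over the pieces, put
$$\|\xi\|_*=\sup_t|\xi(t)|_k+\sup_I\lambda_I^{-1}\|\xi\|_{L^4(I\times(0,1),H^k)} .$$
By duality and the Christ–Kiselev lemma [14], the Duhamel integral of a source $F$ has $*$-norm at most
$$C\sum_I\lambda_I\|F\|_{L^{4/3}(I\times(0,1),H^k)} .$$
It is also at most $C\int|F|_k\,dt$. Since $H^k(\mathbb T^{d-1})$ is an algebra, we obtain, for any function $b(t)$,
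$$
\Big\|\int_0^t\mathcal U(t,t')\,(b\,\xi_1\overline{\xi_2}\xi_3)(t')\,dt'\Big\|_*\le C\sigma(b)\prod_{l=1}^3\|\xi_l\|_*,\qquad\sigma(b)=\sum_I\lambda_I^4\sup_I|b| .\tag{21}
$$
The same holds backward in time. The four kinds of pieces contribute
$$\sigma(L)\le C\Big(\delta^{1/2}V^4+V^{-1/4}+V^{-1/2}+V^{-1}\sum_{j\ge1}j^{-2}\Big)\le CV^{-1/4}.$$
For large $V$, a continuity argument gives $\|\xi\|_*\le CR$ on the interval of existence. Applying (21) to differences gives (i), once existence is known.

*Third step: higher derivatives.* Use the $*$-norm with $k=d$. The function $\xi^{j,\beta}=\partial_t^j\partial_{x'}^\beta\xi$ satisfies the Dirichlet condition. It solves the linear part of (3), with three kinds of sources.

- The term $\kappa'L(2|\xi|^2\xi^{j,\beta}+\xi^2\overline{\xi^{j,\beta}})$. It is absorbed by (21), for $V$ larger than a constant independent of $j$ and $\beta$.
- Linear terms with fewer time derivatives of $\xi$, with coefficients $\partial_t^lv$ or $\partial_t^l(L^2)$.
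- Cubic terms in derivatives of lower order, with coefficients $\partial_t^lL$.

The quantities $\int|\partial_t^lv|$, $\int|\partial_t^l(L^2)|$ and $\sigma(\partial_t^lL)$ are bounded by powers of $V$, uniformly in $n$. The initial values of $\xi^{j,\beta}$ are polynomials in derivatives of $\psi$. By induction on $j$, and for fixed $j$ on $|\beta|$, each $\|\xi^{j,\beta}\|_*$ has a bound of the form (ii).

The equation now bounds $|\partial_1^2\xi|_d$. Its cubic term is absorbed by the one-dimensional inequality $\|\xi\|_{L^6H^d}^3\le C|\xi|_d^{5/2}|\partial_1^2\xi|_d^{1/2}$. Differentiating the equation gives all the other derivatives in $x_1$. In particular $\xi$ is bounded, so it exists throughout by Proposition 5. This proves (ii) for $\mathcal C^{\pm1}$. The case $\kappa=0$ gives it for $S^{\pm1}$. $\Box$

**Remark 12.** For a box at rest, the same proof applies on a single short interval $I$, since $\sigma(L)=CL|I|^{1/2}$. So smooth solutions exist, and depend on their data in a Lipschitz way in $\mathcal H^k$, for a time that depends only on the box and on the $\mathcal H^k$ norm. By iteration, the flow is continuous for $|\cdot|_k$ near any smooth solution on a compact time interval.

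## 7. Proof of the main results

### 7.1 Rearranging the chords

**Proposition 13.** *Let $(\mathbf L,\psi)$ be a state, and let $L_j'=L_j$ for $j\ge2$. Motions of arbitrarily short duration steer $(\mathbf L,\psi)$ to states $(\mathbf L',\psi_f)$ such that either of the following holds, at our choice:*

*(i) $\psi_f$ is arbitrarily close to $e^K\psi$ in $\mathcal H^{2d}$, for a given $K\in\mathfrak k$;*

*(ii) $\psi_f$ is arbitrarily close to $\psi'$ in $H^s$, for a given $s$ and a given $\psi'\in\mathcal E$ with $w(\psi')=w(\psi)>0$.*

**Proof of Proposition 13:** *First step: three stages.* Fix a large $V$, and let $\varepsilon_n\to0$. Proposition 11 gives maps $\mathcal C_n,S_n$ for the box $\mathbf L$, and $\mathcal C_n',S_n'$ for the box $\mathbf L'$. By Proposition 11(ii), along a subsequence, $\mathcal C_n\psi\to\xi$ in $\mathcal E$, and $S_n^{\pm1}$, $S_n'^{\pm1}$ converge strongly to unitary operators $S^{\pm1}$, $S'^{\pm1}$.

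Let $\zeta\in\mathcal R(\xi)$. By Proposition 9 and a diagonal extraction, bending motions of the thin box steer $\mathcal C_n\psi$ to states $\zeta_n\to\zeta$, in times that tend to $0$. We then run the compression of $\mathbf L'$ backward. Equation (1) is invariant under time reversal combined with conjugation, so we reach
$$
\psi_f=\overline{\mathcal C_n'^{-1}\,\overline{\zeta_n}} .\tag{22}
$$
The total duration is $O(1/V)$. Below, $\zeta$ is bounded independently of $V$ in the spaces $\mathcal H^k$ that are used, so (22) is well defined. All error constants are independent of $V$ and $n$.

*Second step: proof of (i).* Take $k=2d$. By Proposition 11(i), $|\xi-S\psi|_k\le CV^{-1/4}$. Let $S_2f=\overline{S'\bar f}$. By Proposition 10(i), we can choose $\zeta$ within $V^{-1/4}$ of $S_2e^KS^{-1}\xi$ in $\mathcal H^k$. Then
$$|\bar\zeta-S'\overline{e^K\psi}|_k\le CV^{-1/4}.$$
Proposition 11(i) and (22) give $|\psi_f-e^K\psi|_k\le CV^{-1/4}$ for large $n$.

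*Third step: matching the chord masses.* We modify the target by a factor $b\in\mathcal A$ close to $1$. For real $b\ge\frac12$, put
$$\rho(b)=w\big(\mathcal C_n'(b\overline{\psi'})\big)-b\,w(\psi').$$
We have $w(S_n'(b\overline{\psi'}))=b\,w(\psi')$, and $e^{i\tau_*\Delta'}-1$ is $O(1/V)$ from $\mathcal H^{k+2}$ to $\mathcal H^k$. Fix $r$. Proposition 11(i) and the properties of $w$ give, on bounded sets of $C^{r+2d+2}$ and for large $V$,
$$\|\rho(b)\|_{C^r}\le CV^{-1/4},\qquad\|\rho(b)-\rho(\tilde b)\|_{C^r}\le CV^{-1/4}\|b-\tilde b\|_{C^{r+2d+2}} .$$
In the same way, $w(\mathcal C_n\psi)=w(\psi')+O(V^{-1/4})$. Define
$$b_0=1,\qquad b_{j+1}=\frac{w(\mathcal C_n\psi)-\rho(b_j)}{w(\psi')} .$$
Each iteration gains a factor $V^{-1/4}$ and loses $2d+2$ derivatives. Fix $J$, and put $\xi_n'=\mathcal C_n'(b_J\overline{\psi'})$. In any prescribed norm $C^r$, we have for large $V$
$$
b_J=1+O(V^{-1/4}),\qquad w(\mathcal C_n\psi)-w(\xi_n')=(b_{J+1}-b_J)\,w(\psi')=O(V^{-J/4}).\tag{23}
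$$

*Fourth step: proof of (ii).* For fixed $V$, Proposition 11(ii) shows that $b_J$ is bounded in $\mathcal A$ and $\xi_n'$ in $\mathcal E$. So we may assume $\xi_n'\to\xi'$. Take
$$\zeta=\frac{w(\xi)}{w(\xi')}\,\overline{\xi'} .$$
Then $w(\zeta)=w(\xi)>0$, so $\zeta\in\mathcal R(\xi)$ by Proposition 10(ii). By (23), $|\bar\zeta-\xi'|_d\le CV^{-J/4}$. The map $\mathcal C_n'^{-1}$ is uniformly Lipschitz for $|\cdot|_d$. So for large $n$,
$$\|\psi_f-b_J\psi'\|\le CV^{-J/4}.$$

Next apply Proposition 11(ii) twice, first to $\xi_n'$ and then to (22), taking $r$ large in (23). This gives $\|\psi_f\|_{H^{2s}}\le CV^q$, where the exponent $q$ depends on $s$ but not on $J$. Choose $J>4q$. By interpolation and (23),
$$\|\psi_f-\psi'\|_{H^s}\le CV^{(q-J/4)/2}+CV^{-1/4},$$
which tends to $0$ as $V\to\infty$. $\Box$

### 7.2 Filling the empty chords

**Proposition 14.** *Every state can be steered, in arbitrarily short time, to a state with $w>0$.*

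**Proof of Proposition 14:** *First step: a fact in one dimension.* Let $x_0\in[0,1]$ and $\tau>0$. Let $\Theta$ be the nonzero odd distribution on $\mathbb T$ defined, on odd test functions, by
$$\Theta(b)=\Big(\frac{e^{i\tau\partial^2}b}{\sin\pi x}\Big)(x_0).$$
It annihilates the range of $e^{-i\tau\partial^2}(\cos\pi x-\cos\pi x_0)e^{i\tau\partial^2}$. The operators $e^{-i\tau\partial^2}e^{\pm i\pi x}e^{i\tau\partial^2}$ are translations by $\pm2\pi\tau$, multiplied by smooth functions of modulus one. Hence
$$\alpha_+(x)\Theta(x+2\pi\tau)+\alpha_-(x)\Theta(x-2\pi\tau)=2\cos(\pi x_0)\Theta(x),\qquad|\alpha_\pm|=1 .$$
If $\Theta$ vanished on an interval longer than $4\pi\tau$, this recurrence would make it vanish everywhere. So it vanishes on no such interval.

*Second step: a linear construction.* Let $(\mathbf L,\psi)$ be the given state. Choose $p_0$, and an open cube $\omega\subset(0,1)^{d-1}$, such that $b_0(x')=\langle\psi(\cdot,x'),e_{p_0}\rangle$ does not vanish on $\omega$. Let $\tau>0$ be small.

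Take tensor products in the first step, and use the compactness of $[0,1]^{d-1}$. We find $b_1,\dots,b_m\in C_c^\infty(\omega)$, extended oddly, such that the functions $e^{i\tau\Delta'}b_j/\mathfrak s$ have no common zero. Put
$$K=\delta\sum_{j=1}^mK_{p+j,\,p_0}(b_j/b_0)\in\mathfrak k .$$
In $H^{2d}$, the coefficient of $e_{p+j}$ in $e^K\psi$ is $\delta b_j+O(\delta^2)+o(1)$ as $p\to\infty$. For $\delta$ small and then $p$ large, we get $w(e^{i\tau\Delta'}e^K\psi)>0$. This condition is open in $\mathcal H^{2d}$.

*Third step: conclusion.* In a box at rest with first side $L_1'$, the equation in physical time is
$$i\partial_\tau\psi=-L_1'^{-2}\partial_1^2\psi-\Delta'\psi+\kappa'L_1'^{-1}|\psi|^2\psi\quad\text{on }\mathbb T^d .$$
As $L_1'\to\infty$, the solution issued from $e^K\psi$ exists up to time $\tau$, and converges there to $e^{i\tau\Delta'}e^K\psi$ in every Sobolev space. Fix $L_1'$ so large that it satisfies $w>0$ at time $\tau$. By Remark 12, the same holds for all smooth data close enough to $e^K\psi$ in $\mathcal H^{2d}$. Proposition 13(i) reaches such data in arbitrarily short time. $\Box$

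### 7.3 Proof of Theorem 2

By Proposition 5, the relation between two states asserted in Theorem 2 is transitive.

Let $(\mathbf L,\psi)$ satisfy $w(\psi)>0$. Proposition 13(ii) relates it, in both directions, to the state $e_1(x_1)\,\mathfrak s(x')\,w(\psi)(x')$ in the box with first side $1$. This function is $\prod\sin(\pi x_j)$ times a positive function independent of $x_1$.

Repeat the operation with the walls $2,\dots,d$. Each step keeps this form, removes the dependence of the positive factor on one more variable, and sets one more side equal to $1$. So every state with $w>0$ is related in both directions to $\prod e_1(x_j)$ in the unit cube. Any two such states are therefore related.

Proposition 14 removes the condition on the initial state. For the target, it suffices to know that states with $w>0$ are dense. Let $c_p(x')$ be the coefficient of $e_p$ in $\psi'$, and put $\delta_p=\|c_p/\mathfrak s\|_\infty+e^{-p}$. Then $\psi'+\delta_pe_p\mathfrak s$ has $w>0$, and it tends to $\psi'$ in $\mathcal E$. It remains to normalize it. $\Box$

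### 7.4 Proof of Theorem 1

Choose $\Lambda$ such that $|\kappa|\Lambda^{2-d}\le\nu_0$. In the cube of side $\Lambda$, consider the trajectories
$$\psi_\theta(\tau)=e^{i\theta-i\mu\tau/\Lambda^2}\phi,\qquad\theta\in\mathbb R .$$
Theorem 2 steers any state arbitrarily close to $e^{i\theta}\phi$ in $H^{s_0}$, at an arbitrarily small time $\tau_1$. The state reached is then arbitrarily close to $\psi_\theta(\tau_1)$. By Proposition 7 and gauge invariance, we can make the solution coincide with $\psi_\theta$ for $\tau\ge T/3$.

Do this for the initial state, with $\theta=0$. Do it also for the complex conjugate of the target, with $\theta=\mu T/\Lambda^2$. Conjugate the second solution and replace $\tau$ by $T-\tau$. The result coincides with $\psi_0$ for $\tau\le2T/3$, and equals the target at time $T$. The two solutions and their motions agree on $[T/3,2T/3]$, so they form a single smooth controlled trajectory. $\Box$

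## 8. Conclusion and perspectives

In dimension three, the walls of the trap control every smooth state of the condensate exactly and in any time, whatever the interaction. Three questions remain.

1. *Dimension two.* The cubic equation is then scale invariant, so a large box does not weaken the interaction. By Theorem 2, exact controllability for a given $\kappa$ would follow from Proposition 7 for a single stationary state.
2. *Constraints.* We do not know what can be reached when the displacement or the speed of the walls is bounded, in particular whether every collapse can still be prevented.
3. *Flat walls.* When $\kappa=0$, flat walls preserve tensor products, so bending cannot be dispensed with. When $\kappa\ne0$, the side lengths alone might give approximate controllability.
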